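\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\def\ep{\varepsilon}
\def\Om{\Omega}
\def\ph{\varphi}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\TT{\mathbb T}
\def\e{{\bf e}}
\def\ii{{\rm i}}
\def\F{\mathscr F}
\def\A{\mathscr A}
\def\X{\mathscr X}
\def\V{\mathscr V}
\def\Div{\operatorname{Div}}
\def\dv{\operatorname{div}}
\def\tr{\operatorname{tr}}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Exa}[Thm]{Example}

\title{Homogenization of conservative nonlinear elastodynamics inducing plasticity and every passive effective behavior}
\author{Claude}
\date{Autonomous unpublished manuscript}
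\begin{document}
\maketitle

\begin{abstract}
We determine the effective behaviors which can be obtained by homogenization of three-dimensional hyperelastic dynamics at small strain. The bodies have unit density, their stored energies are smooth, isotropic, strongly elliptic and positive definite, and they start from rest. Their motions are free of shocks, so that energy is exactly conserved. First, we show that Prandtl--Reuss perfect plasticity, and more generally any law of monotone type with positive definite quadratic free energy, is the homogenized limit of a sequence of periodic media of this kind. Second, we prove that a continuous, possibly nonlinear and nonlocal, relation between the load and the velocity of a clamped body is a homogenized limit if and only if it commutes with time delays and is passive. No microscopic viscosity, magnetic field or initially stored energy is used.
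\end{abstract}

\section{Introduction}
We consider, in a cylinder $Q_T=(0,T)\times\Om$ with three-dimensional base, the sequence of nonlinear elastodynamics systems
\beq\label{main}
\left\{\begin{array}{ll}
\partial^2_{tt}u_n-\Div\big(\partial_M W_n(x,\e(u_n))\big)=f & \mbox{in }Q_T\\[1mm]
u_n=0 & \mbox{on }(0,T)\times\partial\Om\\[1mm]
u_n(0,\cdot)=\partial_tu_n(0,\cdot)=0 & \mbox{in }\Om,
\end{array}\right.
\eeq
where the stored energies $W_n(x,M)$ are isotropic and vanish only at $M=0$. As long as no shock forms, this equation conserves energy and is invariant under time reversal. We ask which effective behaviors, and especially which irreversible ones, may appear as $n\to\infty$.

For linear wave equations, uniformly bounded and coercive coefficients give a limit of the same type \cite{FrMu}, whereas soft inclusions produce frequency-dependent masses \cite{AGMR,MiWi}. S\'anchez-Palencia \cite{San} obtained viscoelastic memory from phases which are already viscous (see \cite{CaHo} for a recent result in this direction). Briane and Casado-D\'iaz \cite{BrCa2}, continuing \cite{BrCa1}, dispensed with microscopic viscosity. They combined soft inclusions with a strong Lorentz force, which does no work, and reached a linear equation of viscoelastic type. Their result is our starting point, and it raises two questions. Can the nonlinear dissipative laws of solid mechanics, above all plasticity, be derived from a conservative body? What is the set of all the laws which can be derived in this way? We answer both.
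\begin{itemize}
\item There is a sequence of periodic energies, with period $1/n$, for which \eqref{main} has shock-free solutions on $[0,T]$ whose velocities converge to the solution $v$ of the Prandtl--Reuss system
\beq\label{PR}
\partial_tv-\Div\sigma=f,\qquad \e(v)-{\bf A}^{-1}\partial_t\sigma\in N_\Sigma(\sigma).
\eeq
Here $\Om$ is a torus, the elasticity tensor ${\bf A}$ and the convex yield set $\Sigma$ are arbitrary, and $N_\Sigma$ is the normal cone. The sequence depends neither on the load nor on the size of the torus. Hardening, viscoplasticity and nonlinear viscoelasticity are obtained as well (Theorem~\ref{thm.per}).
\item In a bounded domain, a continuous map $f\mapsto v$ is a limit of systems \eqref{main} if and only if it commutes with time delays and the kinetic energy never exceeds the work supplied. Adding Lorentz forces to \eqref{main} does not enlarge this set (Theorem~\ref{thm.clo}).
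\end{itemize}

The second result is a nonlinear and dynamic counterpart of the theorem of Camar-Eddine and Seppecher \cite{CES}, who found the closure of the set of static quadratic elastic energies. In dynamics, the responses of finite linear mass-spring networks were characterized by Milton and Seppecher \cite{MiSe} at one frequency, and by Guevara Vasquez, Milton and Onofrei \cite{GMO} at all frequencies. Linear dissipative systems admit conservative extensions \cite{FiSc}, and Sandberg, Delvenne and Doyle \cite{SDD} showed that they are exactly the limits of linear lossless systems. The nonlinear lossless approximations of \cite{SDD} are abstract control systems which draw on a reservoir of initial energy. Networks of nonlinear oscillators approximate all continuous causal operators \cite{LRM}, but there the output is a free linear read-out, so that the balance of work plays no role.

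As regards the first result, friction has been derived for finite-dimensional Hamiltonian systems coupled to a linear bath, see \cite{FKM,BrDB,MPZ}. Rate-independent plasticity was derived from a one-dimensional chain of bistable springs by Puglisi and Truskinovsky \cite{PuTr}, and rigorously by Mielke and Truskinovsky \cite{MiTr}, but that chain is viscous. Undamped chains were explored numerically in \cite{EfTr}. We know of no earlier rigorous derivation of \eqref{PR} from energy-conserving elastodynamics.

The proof has three stages. We first approximate a passive law by a dissipative differential equation. The history of the load is recorded by linear filters, as in \cite{BoCh}, and the difficulty is to stay exactly passive although no energy is available initially. We then replace the differential equation by an undamped network of springs with nonnegative energies. Friction is created by a corrugated potential, an idea going back to Prandtl \cite{Pra}. Our corrugation is helical, like Nash's twist \cite{Nas}, and its amplitude is driven by a velocity sensor, which yields any dissipative force. Lastly, we embed the network in a continuum. As in \cite{CES}, thin stiff bars impose linear constraints. Masses and springs are the dilations of small balls with a very large shear modulus. Such balls remain strongly elliptic when their bulk modulus is negative (compare \cite{LaDr}), and a singular limit argument in the spirit of \cite{KlMa} excludes shocks.

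\subsection*{Notation}
\begin{itemize}
\item $Y=(0,1)^3$, $(e_1,e_2,e_3)$ is the canonical basis of $\RR^3$, and $\TT_L=\RR^3/L\ZZ^3$ for an integer $L\ge1$.
\item $\RR^{3\times3}_s$ is the space of symmetric matrices, $M^D=M-\frac13(\tr M)I$, and $\odot$ is the symmetrized tensor product.
\item $\e(u)$ is the symmetric part of $\nabla u$, and $\e^D(u)$ is its deviatoric part. A field is \emph{rigid} if $\e(u)=0$ and \emph{conformal} if $\e^D(u)=0$. On a ball of $\RR^3$, the conformal fields form a ten-dimensional space of polynomials of degree at most two.
\item $H=L^2(\Om)^3$, with scalar product $\langle\cdot,\cdot\rangle$. All $L^2(\Om)$ norms are written $\|\cdot\|$. Euclidean spaces are finite-dimensional.
\item A dot is a time derivative. The delay $\Theta_h$ is given by $\Theta_hf(t)=f(t-h)$ for $t\ge h$, and $\Theta_hf(t)=0$ for $t<h$.
\item $s^+=\max(s,0)$, and $C$ is a positive constant whose value may change.
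\end{itemize}

\section{Statement of the results}
\subsection{Position of the problem}
Fix $T>0$. The set $\Om$ is either a smooth bounded connected open subset of $\RR^3$, or a torus $\TT_L$, in which case $\partial\Om=\emptyset$ and $H^1_0=H^1$.

\begin{Def}
A function $W\in C^\infty(\overline\Om\times\RR^{3\times3}_s)$ is an \emph{admissible energy} if it has the isotropic form $W(x,M)=\mu(x)|M^D|^2+w(x,\tr M)$, and if there are $c,C>0$ such that for all $x$, $M$ and all $\xi,\xi'\in\RR^3$,
\beq\label{adm}
c|M|^2\le W(x,M)\le C|M|^2,\qquad
\partial_M^2W(x,M)(\xi\odot\xi'):(\xi\odot\xi')\ge c|\xi|^2|\xi'|^2.
\eeq
\end{Def}

Let $\F$ be the set of loads $f\in C^\infty([0,T]\times\overline\Om)^3$ which vanish near $t=0$. Let $\F_n$ consist of those with norm at most $n$ in $C^4([0,T];H^1(\Om))^3$. The set $\F$ is dense in $L^1(0,T;H)$, and $\F_n$ is relatively compact in $C([0,T];H)$.

A \emph{regular solution} of \eqref{main}, for an admissible energy $W$, is a solution in the space $W^{2,\infty}(0,T;H^3(\Om)\cap H^1_0(\Om))^3$. Its velocity and strain are continuous, so it has no shock. Multiplying the equation by $\partial_tu$ gives
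\beq\label{energy}
\frac12\|\partial_tu(t)\|^2+\int_\Om W(x,\e(u(t)))\,dx=\int_0^t\langle f,\partial_tu\rangle\,ds\le\frac12\|f\|^2_{L^1(0,T;H)}.
\eeq
Regular solutions are unique. Indeed, the difference of two of them solves a linear system whose tensor is symmetric, strongly elliptic, continuous, and Lipschitz in $t$, so the inequalities of G\aa rding and Gronwall apply. Uniqueness and \eqref{energy} persist if a Lorentz force $b(x)\times\partial_tu$, with $b\in L^\infty(\Om)^3$, is added to the equation.

\begin{Def}
A \emph{law} on a Hilbert space $E$ is a continuous map $S:L^1(0,T;E)\to C([0,T];E)$, not necessarily linear. It is \emph{autonomous} if $S\Theta_h=\Theta_hS$ for all $h\in[0,T]$. It is \emph{passive} if
\beq\label{passive}
\frac12|Sf(t)|_E^2\le\int_0^t(f,Sf)_E\,ds\qquad\mbox{for all $f$ and all }t\in[0,T].
\eeq
\end{Def}
\noindent
One should think of $Sf$ as the velocity produced by the load $f$. An autonomous law is causal, because $Sf(t)=(S\Theta_{T-t}f)(T)$.

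\subsection{The homogenization results}
Let ${\bf B}:\RR^k\to\RR^{3\times3}_s$ be linear, and let $\A$ be a maximal monotone operator of $\RR^k$ with $0\in\A(0)$. We consider the material of monotone type (see \cite{Alb}) with internal variable $z$, free energy $\frac12|z|^2$ and stress ${\bf B}z$:
\beq\label{mono}
\partial_tv-\Div({\bf B}z)=f,\qquad \partial_tz+\A(z)\ni{\bf B}^t\e(v),\qquad v(0)=0,\quad z(0)=0.
\eeq

\begin{Thm}\label{thm.per}
There exist admissible energies $W_n$, which are $\frac1nY$-periodic in $x$ and depend only on ${\bf B}$, $\A$, $T$, with the following property. Let $\Om=\TT_L$ for any $L$, and let $f\in\F$. Then \eqref{mono} has a unique solution $(v,z)$ with components in $W^{1,\infty}(0,T;L^2(\Om))\cap L^\infty(0,T;H^1(\Om))$, problem \eqref{main} has a regular solution $u_n$ for $n$ large enough, and
\beq\label{conv}
\partial_tu_n\to v\quad\mbox{in }C([0,T];L^p(\Om))^3\quad\mbox{for every }p\in[1,2).
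\eeq
\end{Thm}

The second theorem describes all the laws which can be reached in a clamped body.

\begin{Thm}\label{thm.clo}
Let $\Om$ be a smooth bounded connected open set of $\RR^3$, and let $S$ be a law on $H$. The following assertions are equivalent.
\begin{itemize}
\item[(i)] $S$ is autonomous and passive.
\item[(ii)] There exist admissible energies $W_n$ such that, for every $f\in\F$, problem \eqref{main} has a regular solution $u_n$ for $n$ large enough, and \eqref{conv} holds with $v=Sf$.
\item[(iii)] There exist admissible energies $W_n$ and fields $b_n\in L^\infty(\Om)^3$ such that, for every $f\in\F$, problem \eqref{main} with the additional term $b_n\times\partial_tu_n$ has a regular solution for $n$ large enough, and $\partial_tu_n(t)\rightharpoonup Sf(t)$ weakly in $H$ for every $t$.
\end{itemize}
\end{Thm}

In Theorem~\ref{thm.per}, take $\RR^k=\RR^{3\times3}_s$, ${\bf B}={\bf A}^{1/2}$ and $\A(z)={\bf B}N_\Sigma({\bf B}z)$. With $\sigma={\bf B}z$ this gives the following.

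\begin{Cor}\label{cor}
Let ${\bf A}$ be a symmetric positive definite elasticity tensor, and let $\Sigma\subset\RR^{3\times3}_s$ be a closed convex set containing $0$, for instance the von Mises or the Tresca set. Then the Prandtl--Reuss system \eqref{PR} with zero initial data is, in the sense of \eqref{conv}, the limit of periodic hyperelastic media whose motions satisfy the exact energy balance \eqref{energy}.
\end{Cor}

\begin{Rem}
By \eqref{energy} and \eqref{conv}, the total energy of $u_n(t)$ in Theorem~\ref{thm.per} tends to
\[
\frac12\|v(t)\|^2+\frac12\|z(t)\|^2+\int_0^t\!\!\int_\Om\big({\bf B}^t\e(v)-\partial_tz\big)\cdot z\,dx\,ds.
\]
The last term is the dissipation of \eqref{mono}. This energy is therefore still present in the composite. In our construction it is carried by inclusions of vanishing volume, which is why \eqref{conv} is stated for $p<2$.
\end{Rem}

\begin{Rem}
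As in \cite{BrCa2,CES}, the kinematics is linearized and the contrast is unbounded as $n\to\infty$. The period cell also becomes more complex with $n$. The energies are rank-one convex but in general not convex. The convergence concerns velocities, and hence displacements, on a bounded time interval. We claim no rate, and no convergence of the microscopic stresses.
\end{Rem}

\begin{Exa}
Let $\mathscr M$ be a maximal monotone operator with $0\in\mathscr M(0)$, on a Hilbert space which contains $H$ as a closed subspace. The component in $H$ of the weak solution \cite[Chap.~III]{Bre} of $\dot\xi+\mathscr M\xi\ni f$, $\xi(0)=0$, defines an autonomous passive law. So Theorem~\ref{thm.clo} applies to Kelvin--Voigt solids, to elastic bodies with distributed Coulomb friction, and to the Stokes system. It also applies to linear elastodynamics with a Lorentz force, whose non-reciprocal response is thus imitated by purely elastic bodies. Monotonicity is not needed: one may add to linear elastodynamics any damping $g(\partial_tu)$ with $g$ Lipschitz and $g(v)\cdot v\ge0$.
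\end{Exa}

\subsection{Three approximation results}
A \emph{dissipative field} on a Euclidean space $E$ is a locally Lipschitz map $F:E\to E$ with $F(\xi)\cdot\xi\le0$ for all $\xi$. It satisfies $F(0)=0$. The solution of $\dot\xi=F(\xi)+g$, $\xi(0)=0$, is global, and $|\xi(t)|\le\int_0^t|g|$.

\begin{Pro}\label{pro.ode}
Let $S$ be an autonomous passive law on a Euclidean space $E_0$, let $\mathscr K\subset C([0,T];E_0)$ be compact, and let $\eta>0$. There exist a Euclidean space $E\supset E_0$ and a dissipative field $F$ on $E$ such that, for every $f\in\mathscr K$, the solution of $\dot\xi=F(\xi)+f$, $\xi(0)=0$, satisfies $|P\xi-Sf|\le\eta$ on $[0,T]$. Here $P$ is the orthogonal projection onto $E_0$.
\end{Pro}

A \emph{spring} is a nonnegative function in $C^\infty(\RR)$ which vanishes at $0$ and whose derivatives of order at least two are bounded. A \emph{spring potential} on a Euclidean space is a finite sum $V=\sum_jV_j\circ\ell_j$, where the $V_j$ are springs and the $\ell_j$ are linear forms. Its gradient is globally Lipschitz and vanishes at $0$. The \emph{motion of the network} $V$ under a force $g$ is the solution of
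\[
\ddot q+\nabla V(q)=g,\qquad q(0)=\dot q(0)=0.
\]

\begin{Pro}\label{pro.net}
Let $F$ be a dissipative field on $\RR^d$, let $L_c:E\to\RR^d$ be finitely many linear maps on a Euclidean space $E$, and let $G,\eta>0$. There exist $m$ and a spring potential $V$ on $\RR^d\times\RR^m$ with the following property. For $g\in C([0,T];E)$ with $|g|\le G$, let $\xi$ solve
\beq\label{ode}
\dot\xi=\sum_cL_c^tF(L_c\xi)+g,\qquad\xi(0)=0,
\eeq
and let $(X,(y_c)_c)$ be the motion of the network $\sum_cV(L_cX,y_c)$ under the force $(g,0)$. Then $|\dot X-\xi|\le\eta$ on $[0,T]$.
\end{Pro}

Let $n\ge2$ and $\ep=1/n$. The \emph{blocks} are the open cubes of side $(1-\ep)\ep$, parallel to $Y$ and centered at the points $c\in\ep\ZZ^3$, whose closure lies in $\Om$. Let $\Om_n$ be their union. Let $H_n\subset H$ be the space of fields which are constant on each block and vanish outside $\Om_n$, and let $P_n$ be the orthogonal projection onto $H_n$. Then
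\beq\label{Pn}
|\Om\setminus\Om_n|\to0,\qquad P_n\to I\ \mbox{ strongly in }H.
\eeq
On a torus we set $\e_\ep(v)=\ep^{-1}\sum_{i=1}^3\big(v(\cdot+\ep e_i)-v\big)\odot e_i$. For $U\in H_n$, we write $\e_\ep(U)_c$ for the value of $\e_\ep(U)$ on the block of center $c$.

\begin{Pro}\label{pro.com}
Fix $n\ge2$, $\eta>0$ and one of the following networks:
\begin{itemize}
\item[(a)] $\Om$ is a bounded domain, and the network is a spring potential $V(U,y)$ on $H_n\times\RR^m$;
\item[(b)] $\Om=\TT_L$ with $L\le n$, and the network is $\sum_cV(\e_\ep(U)_c,y_c)$, where $U\in H_n$, $y_c\in\RR^m$, and $V$ is a spring potential on $\RR^{3\times3}_s\times\RR^m$.
\end{itemize}
There exists an admissible energy $W$ such that, for every $f\in\F_n$, problem \eqref{main} with energy $W$ has a regular solution $u$, and
\beq\label{est}
\sup_{[0,T]}\|\partial_tu-\dot U\|_{L^2(\Om_n)}\le\eta+\|f-P_nf\|_{L^1(0,T;H)},
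\eeq
where $(U,y)$ is the motion of the network under the force $(P_nf,0)$. In case (b), $W$ is $\ep Y$-periodic and is the same for all $L\le n$.
\end{Pro}

Section~\ref{s.proof} first deduces the two theorems from these propositions, and then proves the propositions.

\section{Proof of the results}\label{s.proof}
\subsection{Proof of Theorem~\ref{thm.per}}
Let $\ep=1/n$ and let $\A_\ep$ be the Yosida approximation of $\A$. It is monotone and Lipschitz, $\A_\ep(0)=0$, and $\A_\ep(z)\in\A(z-\ep\A_\ep(z))$, see \cite[Chap.~II]{Bre}. Consider the Lipschitz differential equation in $L^2(\Om)^{3+k}$
\beq\label{scheme}
\dot v_n+\e_\ep^*({\bf B}z_n)=g,\qquad\dot z_n+\A_\ep(z_n)={\bf B}^t\e_\ep(v_n),\qquad v_n(0)=0,\quad z_n(0)=0,
\eeq
where $\e_\ep^*$ is the adjoint of $\e_\ep$. Its linear part is skew-symmetric. Hence $g\mapsto(v_n,z_n)$ is $1$-Lipschitz from $L^1(0,T;L^2)$ to $C([0,T];L^2)$. This map commutes with space translations and with delays. For $g=f\in\F$, it follows that $(v_n,z_n)$ is bounded in $W^{1,\infty}(0,T;L^2)\cap L^\infty(0,T;H^1)$. By \eqref{scheme}, $\A_\ep(z_n)$ is then bounded in $L^\infty(0,T;L^2)$.

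A subsequence of $(v_n,z_n)$ thus converges in $C([0,T];L^2)$. The pointwise extension of $\A$ to $L^2(Q_T)^k$ is maximal monotone, so its graph is strongly-weakly sequentially closed, and the limit solves \eqref{mono}. Monotonicity gives uniqueness in the stated class, so the whole sequence converges. This is a classical argument, see e.g.\ \cite{DLS} for perfect plasticity. By \eqref{Pn} and the Lipschitz property, the limit is unchanged if $g=P_nf$. We make this choice from now on, so that
\beq\label{vn}
v_n\to v\quad\mbox{in }C([0,T];H).
\eeq

Now $v_n$ and $z_n$ are constant on each block and vanish elsewhere. Let $s^2$ be the volume of a block and let $z_c$ be the values of $z_n$. Set
\[
\xi=\big(v_n,(sz_c)_c\big),\qquad L_c\xi=\big(s\,\e_\ep(v_n)_c,\,sz_c\big),\qquad
F(M,Z)=\big(-{\bf B}Z,\ {\bf B}^tM-s\A_\ep(Z/s)\big).
\]
The field $F$ is dissipative, and \eqref{scheme} is \eqref{ode} with force $(P_nf,0)$.

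Apply Proposition~\ref{pro.net} with $G=n$ and $\eta=1/n$ to the direct sum of these systems over $L=1,\dots,n$. This gives one potential $V$ for all these tori. Write $X=(U,(Z_c)_c)$ and include $Z_c$ among the variables $y_c$. The network is then of type (b). Proposition~\ref{pro.com} provides an $\ep Y$-periodic admissible energy $W_n$ such that, for $L\le n$ and $f\in\F_n$,
\[
\sup_{[0,T]}\|\partial_tu_n-v_n\|_{L^2(\Om_n)}\le\frac2n+\|f-P_nf\|_{L^1(0,T;H)}.
\]
By \eqref{energy} and H\"older's inequality, the norm of $\partial_tu_n-v$ in $L^p(\Om\setminus\Om_n)$ is at most $C|\Om\setminus\Om_n|^{1/p-1/2}$. Together with \eqref{Pn} and \eqref{vn}, this proves \eqref{conv}. \qed

\subsection{Proof of Theorem~\ref{thm.clo}}
By \eqref{energy}, (ii) implies (iii) with $b_n=0$.

Assume (iii) and let $f\in\F$. Since $W_n\ge0$, the balance \eqref{energy} and the weak lower semicontinuity of the norm give \eqref{passive}. By uniqueness, $\Theta_hu_n$ is the regular solution for the load $\Theta_hf\in\F$, so $S\Theta_hf=\Theta_hSf$. Both properties extend to $L^1(0,T;H)$ by density and continuity. This proves (i).

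Assume (i). The restriction of $P_nS$ to loads with values in $H_n$ is an autonomous passive law on $H_n$. Apply Proposition~\ref{pro.ode} to it, with $\mathscr K$ the closure of $P_n\F_n$. Then apply Proposition~\ref{pro.net} with the single map $L_c=I$. Splitting $X$ along $E=H_n\oplus H_n^\perp$ gives a network of type (a), to which we apply Proposition~\ref{pro.com}. With $\eta=1/n$ at each stage, we obtain an admissible $W_n$ such that, for $f\in\F_n$,
\[
\sup_{[0,T]}\|\partial_tu_n-P_nSP_nf\|_{L^2(\Om_n)}\le\frac3n+\|f-P_nf\|_{L^1(0,T;H)}.
\]
By \eqref{Pn} and the continuity of $S$, $P_nSP_nf\to Sf$ in $C([0,T];H)$. The set $\Om\setminus\Om_n$ is handled as in the previous proof, and (ii) follows. \qed

\subsection{Proof of Proposition~\ref{pro.ode}}
Fix $c\in(0,1)$. In this proof $C$ depends only on $\mathscr K$ and $T$.

\medskip\noindent
{\it First step: a passive law which ignores small loads.}
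For $f\in L^1(0,T;E_0)$ put $\varrho(t)=\big(2\int_0^tf\cdot Sf\big)^{1/2}$. Passivity gives $|Sf|\le\varrho$, and therefore $\varrho(t)\le\int_0^t|f|$. Define $S_1f=(1-c/\varrho)^+Sf$, with value $0$ where $\varrho=0$. Then
\[
f\cdot S_1f=\frac12\frac d{dt}\big((\varrho-c)^+\big)^2,\qquad|S_1f|\le(\varrho-c)^+.
\]
So $S_1$ is an autonomous passive law, and
\beq\label{S1}
|S_1f-Sf|\le c,\qquad S_1f(t)=0\ \mbox{ whenever }\int_0^t|f|\le c.
\eeq

\noindent
{\it Second step: recording the history.}
For $j\ge1$ let $z_j$ solve
\beq\label{zj}
\dot z_j=f-jz_j,\qquad z_j(0)=0.
\eeq
If $z_1=0$ on $[0,t]$, then $f=0$ on $[0,t]$. By compactness there is thus $\kappa>0$ such that
\beq\label{kappa}
f\in\mathscr K,\quad\int_0^t|f|\ge c\quad\Longrightarrow\quad\int_0^t|z_1|^2\ge\kappa.
\eeq
The set $\mathscr H=\{\Theta_hf:f\in\mathscr K,\ 0\le h\le T\}$ is compact in $L^1(0,T;E_0)$. For $g=\Theta_{T-t}f$ we have
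\[
S_1f(t)=S_1g(T),\qquad z_j(t)=\int_0^Te^{-j(T-s)}g(s)\,ds.
\]
These are continuous functions of $g$, and the integrals, for $j\ge1$, separate the points of $\mathscr H$. Let $\delta\in(0,c)$. By the Stone--Weierstrass theorem there are $m\ge2$ and a polynomial map $\Phi_0$ of $z=(z_1,\dots,z_m)$ such that $|\Phi_0(z(t))-S_1f(t)|\le\delta$ for all $f\in\mathscr K$ and all $t$. The locally Lipschitz map $\Phi=(1-\delta/|\Phi_0|)^+\Phi_0$ satisfies, by \eqref{S1},
\beq\label{Phi}
|\Phi(z)-S_1f|\le2\delta,\qquad\Phi(z(t))=0\ \mbox{ whenever }\int_0^t|f|\le c.
\eeq
In particular $\Phi(0)=0$. Let $z_0$ solve
\beq\label{z0}
\dot z_0=f-N\big(z_0-\Phi(z)\big),\qquad z_0(0)=0.
\eeq
The functions $f$ and $\frac d{dt}\Phi(z)$ are bounded uniformly over $\mathscr K$. So we can fix $N$ such that $|z_0-\Phi(z)|\le\delta$. Then $|z_0-S_1f|\le3\delta$, and the passivity of $S_1$ gives
\beq\label{almost}
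\int_0^tN\big(z_0-\Phi(z)\big)\cdot z_0\,ds=\int_0^tf\cdot z_0\,ds-\frac12|z_0(t)|^2\ge-C\delta.
\eeq

\noindent
{\it Third step: storing the energy.}
Choose positive weights with $\sum_{j=0}^m\lambda_j=1$, $\lambda_0=1-c$ and $\lambda_1=c/2$. Set
\[
p=\lambda_0N\big(z_0-\Phi(z)\big)\cdot z_0+\sum_{j=1}^mj\lambda_j|z_j|^2,\qquad w_0=(c\kappa/4)^{1/2}.
\]
Since $\kappa$ does not depend on $\delta$, we may assume that $C\delta\le w_0^2$ in \eqref{almost}. For $f\in\mathscr K$ and $t\in[0,T]$, relations \eqref{kappa}, \eqref{Phi} and \eqref{almost} give the alternative
\beq\label{alt}
p(t)\ge0\qquad\mbox{or}\qquad\int_0^tp\,ds\ge w_0^2,
\eeq
according to whether $\int_0^t|f|\le c$ or not. Add a scalar variable $w$ by
\beq\label{w}
\dot w=p/\max(w,w_0),\qquad w(0)=0.
\eeq
Then $\int_0^{w(t)}\max(s,w_0)\,ds=\int_0^tp\,ds$. In the second case of \eqref{alt} we thus have $w\ge w_0$ and $w\dot w=p$. In the first case, $w\dot w\le p$.

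Let $\xi=(\sqrt{\lambda_0}z_0,\dots,\sqrt{\lambda_m}z_m,w)\in E:=E_0^{m+1}\times\RR$. Embed $E_0$ in $E$ by the isometry $f\mapsto(\sqrt{\lambda_0}f,\dots,\sqrt{\lambda_m}f,0)$. Equations \eqref{zj}, \eqref{z0} and \eqref{w} read $\dot\xi=F_0(\xi)+f$, where $F_0$ is locally Lipschitz and $F_0(0)=0$. Along the trajectories coming from $\mathscr K$ we have $F_0(\xi)\cdot\xi=w\dot w-p\le0$. These trajectories are therefore unchanged if $F_0$ is replaced by
\[
F(\xi)=F_0(\xi)-\big(F_0(\xi)\cdot\xi\big)^+\frac\xi{|\xi|^2},\qquad F(0)=0.
\]
This field is locally Lipschitz because $|F_0(\xi)|=O(|\xi|)$, and it is dissipative. Finally $P\xi=\sum_j\lambda_jz_j$, so $|P\xi-Sf|\le Cc$. We conclude by taking $c$ small. \qed

\subsection{Proof of Proposition~\ref{pro.net}}
The main point is to build an undamped device which reacts to any imposed motion $X$ with a force close to $F(\dot X)$.

\begin{Lem}\label{lem.dev}
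Let $F$ be a dissipative field on $\RR^d$ and let $A,\eta>0$. There is a spring potential $V$ on some $\RR^d\times\RR^m$ with the following property. Let $X\in W^{2,\infty}(0,T)^d$ satisfy $X(0)=\dot X(0)=0$ and $|\ddot X|\le A$, and let $y$ solve $\ddot y+\partial_yV(X,y)=0$, $y(0)=\dot y(0)=0$. Then
\beq\label{dev}
|\partial_XV(X,y)|\le|F(\dot X)|+1\ \mbox{ on }[0,T],\qquad\int_0^T|\partial_XV(X,y)+F(\dot X)|\,dt\le\eta.
\eeq
\end{Lem}

\begin{proof}
Functions of time are extended by zero to $t<0$. All estimates below are uniform in $X$.

\medskip\noindent
{\it First step: reduction to finitely many directions.}
Let $\eta_1>0$. For $0<|\xi_0|\le AT$, the vector $k=-F(\xi_0)+\eta_1\xi_0/|\xi_0|$ satisfies $k\cdot\xi>0$ and $|F(\xi)+k|<2\eta_1$ for $\xi$ near $\xi_0$. Near $0$ we have $|F|<2\eta_1$. Hence there are vectors $k_0=0,k_1,\dots,k_J$ and functions $\ph_j\in C_c^\infty(\RR^d)$, with $\sum_{j=0}^J\ph_j^2=1$ on $\{|\xi|\le AT\}$, such that on the support of $\ph_j$,
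\[
|F(\xi)+k_j|\le2\eta_1,\qquad\mbox{and}\qquad k_j\cdot\xi\ge c_0>0\ \mbox{ if }j\ge1.
\]
Let $\beta:\RR\to[0,1]$ be smooth, with $\beta(0)=0$ and $\beta(s)=1$ for $|s|\ge\theta$. Put
\[
b_j(t)=\beta(k_j\cdot X(t)),\qquad R(t)=\sum_{j=1}^Jb_j^2\,\ph_j(\dot X)^2\,k_j.
\]
Then $|R|\le|F(\dot X)|+2\eta_1$.

For $j\ge1$, divide $[0,T]$ into finitely many intervals of length at most $c_0/(2A|k_j|)$. On an interval where $\ph_j(\dot X)$ is not identically zero, $k_j\cdot\dot X\ge c_0/2$. There, $b_j\ne1$ during a time at most $4\theta/c_0$. It follows that $\int_0^T|R+F(\dot X)|\le2\eta_1T+C\theta$. Choosing $\eta_1$ and then $\theta$ small, we are left with approximating $R$ uniformly by $\partial_XV(X,y)$.

\medskip\noindent
{\it Second step: a device with linear dashpots.}
For $j\ge1$ define $\gamma_j\in C_c^\infty(\RR^d)$ by
\[
\gamma_j(\xi)=\frac{\ph_j(\xi)}{\sqrt{\omega(k_j\cdot\xi)}},\qquad
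\omega(s):={\rm Im}\,\frac1{(1-\ii s)^2}=\frac{2s}{(1+s^2)^2}.
\]
The internal variables are a sensor $Z\in\RR^d$ and $\zeta_1,\dots,\zeta_J\in\mathbb C=\RR^2$. Let $\tau>0$. On the compact set
\beq\label{box}
|Z|\le AT+1,\qquad|\zeta|\le\max_j\|\gamma_j\|_\infty+1,
\eeq
approximate $-\gamma_j(Z)\bar\zeta$ within $\tau$, in the $C^1$ norm, by a trigonometric polynomial
\[
T_j(Z,\zeta)=\sum_lc_{jl}\,e^{\ii(\lambda_{jl}(Z,\zeta)+\vartheta_{jl})},
\]
where $c_{jl}\ge0$, $\vartheta_{jl}\in\RR$ and the $\lambda_{jl}$ are real linear forms. For $\delta>0$ set
\[
\Pi_j=\delta\sum_lc_{jl}\,\beta(s_{jl})\Big(1+\cos\Big(\frac{s_{jl}}\delta+\vartheta_{jl}\Big)\Big),\qquad s_{jl}=k_j\cdot X+\delta\,\lambda_{jl}(Z,\zeta_j).
\]
Each term is a spring evaluated at the linear form $s_{jl}$. This is the reason for the factor $\beta$. The potential energy, kinetic energy and Rayleigh dissipation function of the device are
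\[
\Pi=\frac{\tau^2}2|Z|^2+\sum_j\Big(\frac\delta2|\zeta_j|^2+\Pi_j\Big),\qquad
\frac{\tau^4}2|\dot Z|^2+\frac{\delta^3}2\sum_j|\dot\zeta_j|^2,
\]
\[
\mathscr D=\frac\tau4|2\tau\dot Z-\dot X|^2+\delta^2\sum_j|\dot\zeta_j|^2.
\]
For the imposed motion $X$, the internal variables start from rest and solve
\beq\label{Zzeta}
(1+\tau\partial_t)^2Z=\dot X-\tau^{-2}\sum_j\partial_Z\Pi_j,\qquad
(1+\delta\partial_t)^2\zeta_j=-\delta^{-1}\partial_{\zeta_j}\Pi_j,
\eeq
where $\partial_{\zeta_j}$ is the gradient in $\RR^2$, seen as a complex number. We claim that the reaction of the device satisfies
\beq\label{react}
\partial_X\Pi+\partial_{\dot X}\mathscr D=R+O(\tau)
\eeq
if $\tau$ is small and $\delta$ is small enough in terms of $\tau$. The constants in $O(\tau)$ do not depend on $\tau$ or $\delta$.

Let $\alpha_j=k_j\cdot X/\delta$. As long as all the $(Z,\zeta_j)$ lie in \eqref{box}, we have $|\beta(s_{jl})-b_j|\le C(\tau)\delta$. So, up to errors bounded by $C(\tau)\delta$, the derivative $\partial_X\Pi_j$ equals $b_j{\rm Re}(\ii e^{\ii\alpha_j}T_j)k_j$, and $\delta^{-1}\nabla_{Z,\zeta_j}\Pi_j$ equals $b_j{\rm Re}(e^{\ii\alpha_j}\nabla T_j)$. For $\delta$ small this gives $\tau^{-2}\partial_Z\Pi_j=O(\tau)$ and
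\beq\label{der}
-\delta^{-1}\partial_{\zeta_j}\Pi_j=b_j\gamma_j(Z)e^{\ii\alpha_j}+O(\tau),\qquad
\partial_X\Pi_j=b_j\gamma_j(Z)\,{\rm Im}\big(e^{\ii\alpha_j}\bar\zeta_j\big)k_j+O(\tau).
\eeq

The solution from rest of $(1+\tau\partial_t)^2Z=h$ is $Z(t)=\int_0^\infty se^{-s}h(t-\tau s)\,ds$, and $|\tau\dot Z|\le\sup|h|$. Since $\dot X$ is $A$-Lipschitz, we get
\[
Z=\dot X+O(\tau),\qquad\tau\dot Z=O(1),\qquad\partial_{\dot X}\mathscr D=O(\tau).
\]
Next, $b_j\gamma_j(\dot X)$ is Lipschitz in time, uniformly in $\tau$ and $\delta$, and
\[
\alpha_j(t-\delta s)=\alpha_j(t)-s\,k_j\cdot\dot X(t)+O(\delta s^2).
\]
The same integral formula, applied to the second equation of \eqref{Zzeta}, therefore yields
\beq\label{zeta}
\zeta_j=\frac{b_j\gamma_j(\dot X)\,e^{\ii\alpha_j}}{(1+\ii k_j\cdot\dot X)^2}+O(\tau).
\eeq
For small $\tau$, these estimates keep $(Z,\zeta_j)$ away from the boundary of \eqref{box}. By continuity they hold on all of $[0,T]$. When \eqref{zeta} is inserted in \eqref{der}, the fast phase cancels:
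\[
\partial_X\Pi_j=b_j^2\gamma_j(\dot X)^2\omega(k_j\cdot\dot X)\,k_j+O(\tau)=b_j^2\ph_j(\dot X)^2k_j+O(\tau).
\]
This proves \eqref{react}. We now fix $\tau$ and $\delta$.

\medskip\noindent
{\it Third step: removal of the dashpots.}
We use a finite bath of oscillators, as in \cite{FKM,SDD}. Rescale $(Z,\zeta)$ into a variable $y'$ with unit masses, and put $q=(X,y')$. Then $\Pi$ is a spring potential in $q$, and $\mathscr D=\frac12\sum_i\ell_i(\dot q)^2=\frac12D\dot q\cdot\dot q$ for some linear forms $\ell_i$ and a symmetric matrix $D$. The Fej\'er kernel
\[
\Gamma_N(t)=\sum_{|j|<N}a_j^2\cos(\nu_jt),\qquad a_j^2=\frac1T\Big(1-\frac{|j|}N\Big),\quad\nu_j=\frac{\pi j}T,
\]
is nonnegative, with $\int_0^T\Gamma_N=1$ and $\int_0^Tt\,\Gamma_N\,dt\to0$. Introduce unit masses $p_{ij}$ and the spring potential
\[
V=\Pi(q)+\frac12\sum_{i,j}\big(a_j\ell_i(q)-\nu_jp_{ij}\big)^2,\qquad y=\big(y',(p_{ij})\big).
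\]
Solving the equation for $p_{ij}$ from rest gives
\[
a_j\ell_i(q)-\nu_jp_{ij}=a_j\int_0^t\cos(\nu_j(t-s))\,\ell_i(\dot q(s))\,ds.
\]
Hence $\partial_qV=\nabla\Pi(q)+D\,\Gamma_N*\dot q$, with convolution over $(0,t)$.

Let $q$ be the motion of the second step, and $q_N$ the motion with potential $V$. The function $\dot q$ is Lipschitz, uniformly in $X$, and vanishes at $0$. So $\Gamma_N*\dot q\to\dot q$ uniformly. Moreover $\nabla\Pi$ is Lipschitz, and $|\Gamma_N*h(t)|\le\sup_{[0,t]}|h|$. Gronwall's lemma gives $q_N\to q$ in $C^1([0,T])$, uniformly in $X$. Thus $\partial_XV$ converges uniformly to the left-hand side of \eqref{react}, which proves the lemma.
\end{proof}

We can now prove Proposition~\ref{pro.net}. The solution of \eqref{ode} satisfies $|\xi|\le GT$. Let $C_1$ bound all the $|F(L_c\xi')|$ for $|\xi'|\le GT+1$. Take $V$ from Lemma~\ref{lem.dev} with accuracy $\eta'$ and with
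\[
A=1+\max_c|L_c|\,\Big(G+(C_1+1)\sum_c|L_c|\Big).
\]
We have $\ddot X=g-\sum_cL_c^t\partial_XV(L_cX,y_c)$. Let $[0,t_0]$ be the largest interval on which $|\dot X|\le GT+1$ and $|L_c\ddot X|\le A$ for all $c$. The lemma applies on $[0,t_0]$ to each $L_cX$, extended affinely beyond $t_0$.

The first inequality of \eqref{dev} gives $|L_c\ddot X|\le A-1$. The second one and Gronwall's lemma give $|\dot X-\xi|\le C\eta'$, with $C$ independent of $\eta'$. If $C\eta'<\min(\eta,1)$, continuity forces $t_0=T$, and the proposition follows. \qed

\subsection{Proof of Proposition~\ref{pro.com}}
\subsubsection*{Absence of shocks}
Let $B_j$ be finitely many open balls with disjoint closures in $\Om$. For $i=1,2,3$, let $O_i$ be the union of the concentric balls with radii multiplied by $i/4$. Let $\chi\ge0$ be smooth, positive exactly on $\bigcup_jB_j$, and equal to $1$ on $O_3$. Let $\psi_j\in C_c^\infty(O_1\cap B_j)$ be nonnegative with integral one. Given springs $V_j$ and a positive function $a\in C^\infty(\overline\Om)$, we use the energies
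\beq\label{W}
W(x,M)=\frac{a(x)}2|M|^2+\frac\Lambda2\chi(x)|M^D|^2+\sum_j\psi_j(x)V_j(\tr M).
\eeq
We write $\int_\Om W(x,\e(u))\,dx=\frac12Q(u)+\V(u)$, where
\[
Q(u)=\int_\Om\big(a|\e(u)|^2+\Lambda\chi|\e^D(u)|^2\big)dx,\qquad\V(u)=\sum_j\int_\Om\psi_jV_j(\dv u)\,dx.
\]
For $w\in H^1_0$ of a ball, integration by parts gives
\beq\label{id}
\int|\e^D(w)|^2=\frac12\int|\nabla w|^2+\frac16\int(\dv w)^2.
\eeq
Using a cut-off function, we deduce that for any $w\in H^1(O_{i+1})^3$,
\beq\label{korn}
\|\nabla w\|_{L^2(O_i)}\le C\big(\|\e^D(w)\|_{L^2(O_{i+1})}+\|w\|_{L^2(O_{i+1})}\big),\qquad i=1,2.
\eeq

\begin{Lem}\label{lem.reg}
Fix $n$ and all the data in \eqref{W} except $\Lambda$. For $\Lambda$ large enough, $W$ is admissible and \eqref{main} has a regular solution for every $f\in\F_n$.
\end{Lem}

\begin{proof}
We have $0\le V_j(s)\le Cs^2$, $|V_j''|\le C$, and $|(\xi\odot\xi')^D|^2\ge\frac12|\xi|^2|\xi'|^2$. So \eqref{adm} holds for $\Lambda$ large.

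Put $\mathscr Lu=-\Div(a\,\e(u)+\Lambda\chi\,\e^D(u))$ and $p(x,s)=\sum_j\psi_j(x)V_j'(s)$. Let $J_h$ be the convolution with an even mollifier whose radius $h$ is less than a quarter of the radii of the balls. We first solve, with the initial and boundary conditions of \eqref{main},
\beq\label{moll}
\partial^2_{tt}u+\mathscr Lu=f+\nabla J_h\pi,\qquad\pi=p(x,J_h\dv u).
\eeq
The nonlinear term is a smooth and globally Lipschitz map from $H$ to $H^1(\Om)^3$. So \eqref{moll} has a solution on $[0,T]$, which vanishes near $t=0$. Differentiation in time and elliptic regularity show that $u\in C^\infty([0,T];H^3(\Om))^3$. Set
\[
u_k=\partial_t^ku,\qquad d_k=(J_h\dv u_k)|_{O_1},\qquad E_k=\|u_{k+1}\|^2+Q(u_k),
\]
\[
\mathscr E=\sum_{k=0}^4E_k+\sum_{k=0}^2\|u_k\|_{H^3(O_2)}^2.
\]
Suppose that $\mathscr E\le R$ on an interval $[0,t_0]$. We show that $\mathscr E\le C$ there if $\Lambda\ge\Lambda(R)$. Here and below, $C$ does not depend on $R$, $\Lambda$, $h$, $t_0$ or $f\in\F_n$.

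The energy identity for \eqref{moll} and $V_j\ge0$ give $E_0+\|u_0\|^2\le C$. By \eqref{korn},
\beq\label{dk}
\|d_k\|_{L^2}^2\le C\|u_k\|^2+C\Lambda^{-1}E_k.
\eeq
On $O_3$ the operator $\Lambda^{-1}\mathscr L$ is strongly elliptic with smooth coefficients, uniformly for $\Lambda\ge1$. The interior elliptic estimate gives, for $k\le2$,
\[
\|u_k\|_{H^3(O_2)}\le C\|u_k\|+C\Lambda^{-1}\big(\|\partial_t^kf\|_{H^1}+\|u_{k+2}\|_{H^1}+\|\partial_t^k\pi\|_{H^2}\big).
\]
The sum in parentheses is bounded in terms of $R$, by Korn's inequality and because $H^2(O_1)$ is an algebra embedded in $L^\infty(O_1)$. For $\Lambda\ge\Lambda(R)$ we thus have
\beq\label{inf}
\|u_k\|_{H^3(O_2)}+\|d_k\|_{L^\infty}\le C(1+\|u_k\|),\qquad k\le2.
\eeq

Let $1\le k\le4$, and assume that $E_i\le C$ for $i<k$. Then $\|u_i\|\le C$ for $i\le k$. By \eqref{dk} and \eqref{inf},
\[
\|d_i\|_{L^2}\le C\ \ (i<k),\qquad\|d_i\|_{L^\infty}\le C\ \ (i\le\min(k,2)),\qquad\|d_k\|^2_{L^2}\le C+C\Lambda^{-1}E_k.
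\]
Write $\partial_t^k\pi=p'd_k+r_k$, where primes are derivatives of $p$ in $s$, taken at $(x,d_0)$. Both $r_k$ and $\dot r_k$ are sums of products $d_{i_1}\cdots d_{i_l}$ with bounded coefficients, with $l\ge2$ and positive indices. The indices add up to $k$ for $r_k$, and to $k+1\le5$ for $\dot r_k$. At most one index in each product exceeds $2$. Hence
\[
\|r_k\|_{L^2}\le C,\qquad\|\dot r_k\|_{L^2}\le C(1+\|d_k\|_{L^2}).
\]
Differentiating \eqref{moll} $k$ times and testing with $u_{k+1}$, we get
\[
\frac d{dt}\Big[\frac{E_k}2+\int_{O_1}\Big(\frac{p'}2d_k^2+r_kd_k\Big)dx\Big]
=\langle\partial_t^kf,u_{k+1}\rangle+\int_{O_1}\Big(\frac{p''}2d_1d_k^2+\dot r_kd_k\Big)dx.
\]
The integral on the left is at most $C+C\Lambda^{-1}E_k$ in absolute value. The right-hand side is at most $C(1+E_k)$. For $\Lambda$ large, Gronwall's lemma gives $E_k\le C$.

By induction and \eqref{inf}, $\mathscr E\le C_*$ on $[0,t_0]$, with $C_*$ independent of $R$. Take $R=2C_*$. Since $\mathscr E$ is continuous and $\mathscr E(0)=0$, the bound holds on $[0,T]$ for all large $\Lambda$.

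Fix such a $\Lambda$. Global elliptic regularity for $\mathscr L$ now bounds $u$ in $W^{2,\infty}(0,T;H^3(\Om))^3$, uniformly in $h$. As $h\to0$, a subsequence converges weakly-$*$ in this space and strongly in $C^1([0,T]\times\overline\Om)^3$. The limit is a regular solution.
\end{proof}

\subsubsection*{Linkages}
The \emph{bodies} are the blocks, finitely many balls and, if $\Om$ is a bounded domain, the exterior $\RR^3\setminus\overline\Om$. Their closures are assumed to be disjoint. Let $D$ be the open set left between them.

A \emph{linkage} consists of finitely many \emph{frames} and \emph{bars}. The frames are disjoint subsets of $D$, each being a connected finite union of closed segments. The bars are disjoint closed segments. Each end of a bar lies either on a frame, or at a smooth boundary point of a body to which the bar is not tangent. A bar has no other point in common with the frames and the closed bodies.

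A \emph{configuration} assigns a conformal field to each ball, and a rigid field to each other body and to each frame. It is \emph{compatible} if, for every bar $[x_0,x_1]$, the fields $\phi_0,\phi_1$ of the objects at its ends satisfy
\beq\label{bar}
\big(\phi_1(x_1)-\phi_0(x_0)\big)\cdot(x_1-x_0)=0.
\eeq
The next lemma is a body-and-bar variant of the truss syntheses of \cite{CES,MiSe}.

\begin{Lem}\label{lem.link}
Let $D'\subset D$ be a connected open subset of $\RR^3$. Consider bodies which each border on $D'$ along a smooth open piece of their boundary, this piece being the whole sphere for a ball. Consider finitely many linear forms in the fields of these bodies, which vanish when all the fields equal one rigid field. There is a linkage, contained in $D'$ except for ends of bars on these pieces, such that the fields of the bodies extend to a compatible configuration if and only if all the forms vanish.
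\end{Lem}

\begin{proof}
We first treat the frames as labels carrying rigid fields. A \emph{contact} at a point $x$, with direction $\nu$, between an object with field $\phi$ and a frame with field $\phi'$, is the condition $(\phi(x)-\phi'(x))\cdot\nu=0$. If the object is a body, $x$ is taken on its given boundary piece and $\nu$ points strictly outwards. Otherwise $x\in D'$. Since $\phi'\cdot\nu$ is constant along $x+\RR\nu$, a contact is condition \eqref{bar} for a bar $[x,x+s\nu]$ of any length. All contact points will be distinct.

Introduce a reference frame, and subtract its field from all the fields. This affects neither the contacts nor the given forms. We use four operations.
\begin{itemize}
\item {\it Slider.} A rigid field whose horizontal components vanish on an open set is a translation $qe_3$. So finitely many horizontal contacts with the reference frame restrict a new frame exactly to these translations. We call it a slider, with value $q$.
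\item {\it Reading.} A contact with $\nu_3\ne0$ between a body and a new slider gives the slider the value $\phi(x)\cdot\nu/\nu_3$. Such forms span the dual of the space of fields of the body. Indeed, a rigid field vanishing on a piece of surface is zero, and by \eqref{id} so is a conformal field vanishing on a sphere. A basis of these forms remains a basis under small perturbations, so the points can be taken distinct.
\item {\it Linear combination.} Let $q'$, $q''$ be slider values and $\alpha',\alpha''\in\RR$. Take a new frame and a new slider with value $q$. Choose $x\in D'$ and $s>0$ small. Connect the new frame by vertical contacts to the reference frame and to the sliders $q'$, $q''$, $q$, respectively on the vertical lines through $x$, $x+se_1$, $x+se_2$ and $x+s(\alpha'e_1+\alpha''e_2)$. The vertical component of a rigid field is an arbitrary affine function of the horizontal coordinates. So these four contacts can be satisfied exactly when $q=\alpha'q'+\alpha''q''$.
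\item {\it Locking.} A vertical contact between a slider and the reference frame imposes $q=0$.
\end{itemize}
The first three operations do not restrict the objects introduced earlier. With them, each given form becomes the value of a slider, which we then lock.

Now replace the contacts by short disjoint bars, and construct the frames one after the other. For a given frame, prolong slightly the bars at the ends which belong to it. Join the tips by polygonal paths in $D'$ which avoid the bars and the previous frames. This is possible because a connected open subset of $\RR^3$ remains connected when finitely many segments are removed.
\end{proof}

\subsubsection*{Approximation of a linkage by a continuum}
Fix bodies, a linkage, and a spring $V_j$ for each ball. Let $\X\subset H$ be the finite-dimensional space obtained by taking the compatible configurations with zero exterior field, restricting them to the blocks and balls, and extending by zero to $D$. The idealized motion $\bar u(t)\in\X\oplus L^2(D)^3$ is defined by
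\beq\label{ideal}
\langle\partial^2_{tt}\bar u,\phi\rangle+\V'(\bar u)\phi=\langle f,\phi\rangle\quad\forall\,\phi\in\X\oplus L^2(D)^3,\qquad\bar u(0)=\partial_t\bar u(0)=0.
\eeq
This is a globally Lipschitz differential equation. In \eqref{W} we choose
\beq\label{a}
a=r^3+r^{-5/2}\theta_r+K\kappa_r.
\eeq
Here $\theta_r$ is smooth with values in $[0,1]$, equals $1$ on the $r$-neighborhood of the bars, and vanishes outside their $2r$-neighborhood. The smooth function $\kappa_r\ge0$ is positive exactly on the blocks and on the open $r$-neighborhoods of the frames.

\begin{Lem}\label{lem.cont}
Fix $n$ and $\eta>0$. If $r$ is small enough, then $K$ large enough, and then $\Lambda$ large enough, the regular solution $u$ of Lemma~\ref{lem.reg} satisfies $\sup_{[0,T]}\|\partial_tu-\partial_t\bar u\|\le\eta$ for all $f\in\F_n$.
\end{Lem}

\begin{proof}
For fixed $r$ there is $K(r)$ with the following property when $K,\Lambda\ge K(r)$. Every $w\in H^1_0(\Om)^3$ with $\|w\|^2+Q(w)\le1$ is within distance $r$, in $H$, of a field $\tilde w\in H^1_0(\Om)^3$ such that
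\beq\label{tilde}
\kappa_r\e(\tilde w)=0,\qquad\chi\,\e^D(\tilde w)=0,\qquad\int_\Om\theta_r|\e(\tilde w)|^2dx\le r^{5/2}.
\eeq
Indeed, a sequence of counterexamples with $K,\Lambda\to\infty$ would be bounded in $H^1$, since $a\ge r^3$. A subsequence would converge in $H$ to a field satisfying \eqref{tilde}, which is absurd.

It now suffices to prove convergence along any sequence $r\to0$ such that $K,\Lambda\ge\max(K(r),1/r)$ and Lemma~\ref{lem.reg} applies. We write $Q_r$ for the corresponding forms.

\medskip\noindent
{\it First step: if $w_r\rightharpoonup w$ in $H$ and $Q_r(w_r)\le C$, then $w\in\X\oplus L^2(D)^3$ and $w_r\to w$ in $H^1(O_1)^3$.}

By homogeneity we may assume $\|w_r\|^2+Q_r(w_r)\le1$. The fields $\tilde w_r$, extended by zero outside $\Om$, define configurations. Their components on the blocks and balls converge to those of $w$, because they lie in finite-dimensional spaces.

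Consider a bar $[x_0,x_1]$ with unit direction $\nu$. For $y\perp\nu$ with $|y|<cr$, where $c>0$ is small and fixed, integrate $\e(\tilde w_r)\nu\cdot\nu$ along the line $x_0+y+\RR\nu$. At an end lying on a frame, stop at $x_i+y$. At an end lying on a body, stop on its boundary, at distance $O(|y|)$ from $x_i$. Then average over $y$. A frame contributes exactly $\phi_i(x_i)\cdot\nu$, since its field is affine. A body contributes $\phi_i(x_i)\cdot\nu+O(r)$. By \eqref{tilde} and the Cauchy--Schwarz inequality,
\[
\big|\big(\phi_1(x_1)-\phi_0(x_0)\big)\cdot\nu\big|\le Cr+Cr^{-1}r^{5/4}\to0.
\]
The vector of these elongations is a linear function of the body fields plus a linear function of the frame fields. The range of the latter function is closed. So the limit body fields extend to a compatible configuration, that is, $w\in\X\oplus L^2(D)^3$.

Moreover $\e^D(w_r)\to0$ in $L^2(O_3)$. By \eqref{korn} with $i=2$ and Rellich's theorem, $w_r\to w$ in $L^2(O_2)^3$. Then \eqref{korn} with $i=1$, applied to $w_r-w$, gives the convergence in $H^1(O_1)^3$.

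\medskip\noindent
{\it Second step: for each $\phi\in\X$ there are $\phi_r\in H^1_0(\Om)^3$, equal to $\phi$ on the blocks and balls, with $\phi_r\to\phi$ in $H$ and $Q_r(\phi_r)\to0$.}

Extend $\phi$ to a compatible configuration. On the $3r$-neighborhood of each body or frame, use its polynomial field. By non-tangency, there is $C_0$ such that these neighborhoods meet the $3r$-neighborhood of a bar $[x_0,x_1]$ only within distance $C_0r$ of the corresponding ends. By \eqref{bar} there is a rigid field $\phi_*$ with $\phi_*(x_i)=\phi_i(x_i)$ for $i=0,1$. On the $3r$-neighborhood of the bar, use
\[
\phi_*+\sum_{i=0,1}\vartheta\Big(\frac{|x-x_i|}{C_0r}\Big)(\phi_i-\phi_*),
\]
where $\vartheta$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. These definitions agree on the overlaps. The resulting field and its gradient are bounded uniformly in $r$. Near the bar, its strain is supported in a set of volume $O(r^3)$.

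Multiply this field by a $(1/r)$-Lipschitz cut-off function, equal to $1$ within distance $2r$ of the bodies and the linkage, and to $0$ beyond distance $3r$. The product $\phi_r$ tends to $\phi$ in $H$. The terms in $K$ and $\Lambda$ vanish on it, and
\[
Q_r(\phi_r)\le Cr^3r^{-2}+Cr^{-5/2}r^3\to0.
\]
If instead $\phi$ is smooth and compactly supported in $D$ minus the linkage, the same properties hold with $\phi_r=\phi$. Such fields are dense in $L^2(D)^3$.

\medskip\noindent
{\it Third step: passage to the limit.}

Let $f_r\in\F_n$, let $t_r\in[0,T]$, and let $u_r$ be the regular solutions. After extraction, $f_r\to f$ in $C([0,T];H)$ and $t_r\to t_*$. Since \eqref{ideal} depends continuously on the load, it suffices to show that $\partial_tu_r(t_r)\to\partial_t\bar u(t_*)$ in $H$ along a subsequence, where $\bar u$ corresponds to $f$.

By \eqref{energy}, $\|\partial_tu_r\|$ and $Q_r(u_r)$ are uniformly bounded. So we may assume that $u_r(t)\rightharpoonup u(t)$ in $H$ for every $t$, and the first step applies to $u_r(t)$. Test the equation with the fields $\phi_r$ of the second step. The contribution of $Q_r$ is at most $Q_r(u_r)^{1/2}Q_r(\phi_r)^{1/2}$, which tends to $0$. Hence, uniformly in $t$,
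\[
\langle\partial_tu_r(t),\phi\rangle\to\int_0^t\big(\langle f,\phi\rangle-\V'(u)\phi\big)\,ds.
\]
It follows that $u=\bar u$. By density, it also follows that
\[
\langle\partial_tu_r(t_r),\partial_t\bar u(t_*)\rangle\to\|\partial_t\bar u(t_*)\|^2.
\]
Finally, \eqref{energy} and the energy identity for \eqref{ideal} give
\[
\limsup\frac12\|\partial_tu_r(t_r)\|^2\le\int_0^{t_*}\langle f,\partial_t\bar u\rangle\,ds-\V(\bar u(t_*))=\frac12\|\partial_t\bar u(t_*)\|^2.
\]
The last two relations imply the strong convergence.
\end{proof}

\subsubsection*{End of the proof}
{\it Case (a).} Write $V(q)=\sum_{j=1}^JV_j(\ell_j(q))$ with $q=(U,y)$. Between the blocks, place balls $B_1,\dots,B_{J+m}$ of a small radius $\rho$. The first $J$ balls carry the springs $V_j$, and the others carry the zero spring. Let $\delta_j(x)=\frac13(x-x_j)$ on the ball $B_j$ of center $x_j$, and $\delta_j=0$ elsewhere. Then $\dv\delta_j=1$ in $B_j$, and $s_\rho:=\|\delta_j\|\to0$ as $\rho\to0$. Define
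\[
I_\rho q=U+\sum_{j=1}^J\ell_j(q)\,\delta_j+\frac1{s_\rho}\sum_{l=1}^my_l\,\delta_{J+l}.
\]
Let $\mathscr N$ be spanned by the rotations of the blocks about their centers and the rigid fields of the balls. It is orthogonal to $H_n$ and to the range of $I_\rho$.

Fields $\phi$ on the blocks and balls belong to ${\rm Ran}\,I_\rho\oplus\mathscr N$ if and only if
\beq\label{constr}
\nabla\dv\phi=0\ \mbox{ in every ball},\qquad\dv\phi(x_j)=\ell_j(U,y)\ \mbox{ for }j\le J,
\eeq
where $U$ is formed by the values of $\phi$ at the centers of the blocks, and $y_l=s_\rho\dv\phi(x_{J+l})$. Impose these conditions on the differences between the fields of the bodies and the field of the exterior. In this form they are satisfied by a common rigid field. The set $D$ is connected, so Lemma~\ref{lem.link} provides a linkage with $\X={\rm Ran}\,I_\rho\oplus\mathscr N$.

The solution of \eqref{ideal} splits as $\bar u=I_\rho q+u'$, with $u'\in\mathscr N\oplus L^2(D)^3$, and $\V(\bar u)=V(q)$. The acceleration of $u'$ is the projection of $f$ onto a space orthogonal to $H_n$. Hence
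\[
\|\partial_tu'\|\le\|f-P_nf\|_{L^1(0,T;H)}.
\]
The remaining equation is
\[
I_\rho^*I_\rho\,\ddot q+\nabla V(q)=I_\rho^*f,\qquad q(0)=\dot q(0)=0.
\]
As $\rho\to0$, we have $I_\rho^*I_\rho=I+s_\rho^2\sum_j\ell_j\otimes\ell_j\to I$. Also $I_\rho^*f\to(P_nf,0)$ uniformly in $t$ and in $f\in\F_n$, because the $L^2$ norm of $f$ on the balls tends uniformly to zero. By Gronwall's lemma we can fix $\rho$ such that $\dot q$ is within $\eta/2$ of the velocity of the network. Since $I_\rho q=U$ on $\Om_n$, Lemmas~\ref{lem.reg} and~\ref{lem.cont} give \eqref{est}.

\medskip\noindent
{\it Case (b).} The part of the open cell $c+\ep Y$ outside the closed blocks is a connected union of three slabs. Place $J+m$ balls in it, in the same way in every cell. Impose \eqref{constr} in this cell, with $\ell_j(\e_\ep(U)_c,y_c)$ in place of $\ell_j(U,y)$. These conditions involve only the balls of the cell and the four blocks centered at $c$ and $c+\ep e_i$. They are satisfied by a common rigid field, since $\e_\ep$ and $\dv$ vanish on it.

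Lemma~\ref{lem.link} gives a linkage inside the open cell, which we repeat periodically. We take the cut-off functions in \eqref{W} and \eqref{a} periodic as well. The computation of case (a) then applies, with the sums in $I_\rho$ extended over all cells. The parameters $\rho$, $r$, $K$, $\Lambda$ are chosen in this order, and each only has to be small enough or large enough. So one choice serves the finitely many tori $\TT_1,\dots,\TT_n$. This completes the proof of Proposition~\ref{pro.com}. \qed

\end{document}
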